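\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{\z@}{2ex}{-.5em}{\normalfont\bfseries}}
\makeatother
\numberwithin{equation}{subsection}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}
\newtheorem*{ex}{Example}
\newcommand{\mc}{\mathcal}
\newcommand{\mb}{\mathbb}
\newcommand{\F}{\mc F}
\newcommand{\G}{\mc G}
\newcommand{\LL}{\mc L}
\newcommand{\X}{\mc X}
\newcommand{\Y}{\mc Y}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\CCt}{\mathrm{CC}^{\mathrm{tr}}}
\newcommand{\Ss}{\mathrm{SS}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\R}{\mathrm R}
\newcommand{\Cx}{\mathsf C}
\newcommand{\Gm}{\mb G_{\mathrm m}}

\begin{document}
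\title{Pushforward of characteristic cycles on algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}
Let $k$ be a perfect field of characteristic $p>0$, and let $\Lambda$ be a finite local ring of residue characteristic $\ell\neq p$. To a constructible complex $\F$ on a smooth $k$-scheme $X$, Beilinson \cite{B} attached a closed conical subset $\Ss(\F)$ of $T^*X$, and Saito \cite{S1} attached a cycle $\CC(\F)$ supported on it. A morphism $f\colon X\to Y$ gives a correspondence $T^*X\leftarrow f^*T^*Y\to T^*Y$, whose actions on closed subsets and on cycle classes are written $f_\circ$ and $f_!$. Saito conjectured that $\CC(\R f_*\F)=f_!\CC(\F)$ in the Chow group of $f_\circ\Ss(\F)$ whenever $f$ is proper on the support of $\F$ \cite[Conjecture 1]{S2}. Abe \cite{A} proved this for separated schemes after inverting $p$.

Many sheaves of interest, such as equivariant sheaves and sheaves on moduli of bundles, live on stacks. Singular supports and characteristic cycles extend to stacks by smooth descent. The pushforward formula cannot be obtained in this way, since rational equivalence is not a local relation. In this paper we construct a rational equivalence which depends on no choice, and we deduce the following theorem.

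\begin{thmA}
Let $f\colon\X\to\Y$ be a representable morphism of finite type between equidimensional smooth algebraic stacks over $k$. Let $\F$ be a constructible complex of $\Lambda$-modules of finite Tor-dimension on $\X$ whose support is proper over $\Y$. Then
\[
 \CC(\R f_*\F)=f_!\CC(\F)\quad\text{in }\CH_{\dim\Y}\bigl(f_\circ\Ss(\F)\bigr).
\]
\end{thmA}

The coefficients are integers. The stacks need not be separated, quasi-compact, or quotient stacks, and their stabilizers are arbitrary. The Chow group is recalled in the appendix. For stacks of finite type with affine stabilizers it is the group of Kresch \cite{Kr}; in particular it is the usual one for schemes and the equivariant one \cite{EG} for quotient stacks.

Without representability the formula has to be corrected. Suppose that $f$ is of Deligne--Mumford type with finite relative inertia. Let $\iota\colon\mc I\to\X$ be the stack of pairs $(x,\gamma)$, where $\gamma$ is an automorphism of $x$ over $\Y$ of order prime to $p$. It is smooth, and $T^*\mc I$ is the $\gamma$-invariant part of $\iota^*T^*\X$. We decompose $\iota^*\F\otimes^{\mb L}_\Lambda\overline{\mb F}_\ell=\bigoplus_\zeta\F_\zeta$ according to the eigenvalues of $\gamma$, and we put
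\[
 \CCt(\F):=\sum_\zeta[\zeta]\cdot\CC(\F_\zeta),
\]
where $[\zeta]\in\overline{\mb Q}_\ell$ is the Teichm\"uller lift. Let $\Ss^{\mathrm w}(\F)$ be the part of $\Ss(\F)$ lying over the points whose relative stabilizer has order divisible by $p$.

\begin{thmB}
In Theorem A, assume instead of representability that $f$ is of Deligne--Mumford type with finite relative inertia of order prime to $\ell$. Then $\CCt(\F)$ is supported on $\iota^*\Ss(\F)\cap T^*\mc I$, and
\[
 \CC(\R f_*\F)=(f\iota)_!\CCt(\F)\quad\text{in }
 \CH_{\dim\Y}\bigl(f_\circ\Ss(\F)\setminus f_\circ\Ss^{\mathrm w}(\F),\overline{\mb Q}_\ell\bigr).
\]
\end{thmB}

Nothing is removed when $f$ is tame. For wild $f$ the removal is necessary: by Example \ref{wild}, the characteristic cycles on the inertia stack do not determine the left side. We do not give a formula for the wild contribution.

Before \cite{A}, Saito had treated projective schemes over a point \cite{S1} and projective morphisms with $\dim f_\circ\Ss(\F)\le\dim Y$, under some further hypotheses \cite{S3}. Umezaki, Yang and Zhao had treated characteristic classes of smooth projective varieties over finite fields \cite{UYZ}. For recent work on schemes, see \cite{SXY,BXY}. Theorem B has the shape of the Riemann--Roch formulas of Kawasaki and To\"en \cite{T}; an index formula for constructible functions on orbifolds is in \cite{MT}. Our proofs do not use the main theorems of \cite{A} and \cite{S3}.

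\subsection{}
Our starting point is that of \cite{A}. By Laumon's stationary phase, the intersection number of $\CC(\F)$ with $d\phi$ is the rank of the nearby cycles of $\F\otimes\LL(t\phi)$ at $t=\infty$, where $\LL$ is the Artin--Schreier sheaf. We take a function $\phi$ on $X$ and a function $\psi$ on $Y$, give them different weights, and study
\[
 \F\otimes\LL(t^{\alpha}\phi+t\,\psi\circ f),\qquad 0<\alpha\le1 .
\]
The ranks of its nearby cycles turn out to be intersection numbers with a cycle $\CC_\alpha$ on $T^*X\oplus f^*T^*Y$, which is local on $X$ and $Y$. For $\alpha$ just below $1$, this is essentially the normal cone which defines $f_!\CC(\F)$. For $\alpha$ near $0$, it computes $\CC(\R f_*\F)$. It jumps finitely often, and the cycles on the two sides of a jump are the two limits of one $\Gm$-orbit. These orbits form the rational equivalence.

\subsection{}
The cycles $\CC_\alpha$ have denominators. If $f$ is the Frobenius of $\mb A^1$ and $\F=\Lambda$, then in fiber coordinates $(\xi,\eta)$ one finds
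\[
 -[\xi=0],\qquad-\tfrac1p[\xi^p+\eta=0],\qquad-\tfrac1p[\eta=0]
\]
for $\alpha>1/p$, $\alpha=1/p$ and $\alpha<1/p$. We show that the denominators are always paid for by inseparability over $T^*Y$. This condition can be expressed in Milnor $K$-theory. It is preserved by the operations of intersection theory, and on $T^*Y$ it becomes ordinary integrality.

Several further ideas are borrowed. The passage from a continuity statement to a cycle follows \cite{S1}. Our treatment of $p=2$ adapts the integrality proof of Beilinson and Deligne given there. The jumps are analogous to Laurent's slopes of $\mc D$-modules \cite{Lt}. Canonical rational equivalences were used to reach stacks by Kresch \cite{Kr0}.

\medskip
In \S\ref{s1} we collect what is needed on nearby cycles. The cycles $\CC_\alpha$ are constructed in \S\ref{s2}, and their denominators are studied in \S\ref{s3}. The two theorems are proved together in \S\ref{s4}.

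\subsection*{Notations and conventions}
\begin{itemize}
\item Stacks are algebraic in the sense of \cite{LMB} and locally of finite type over $k$. A \emph{chart} is a smooth morphism of pure relative dimension from an algebraic space of finite type. An \emph{atlas} is a surjective disjoint union of charts.
\item Extension of scalars to $\overline{\mb F}_\ell$ preserves $\Ss$ and $\CC$ and commutes with $\R f_*$ (cf.\ \cite{S2,Z}). We therefore use $\overline{\mb F}_\ell$-coefficients, and $D(X)$ is the bounded constructible derived category. Ranks $\rk$ and Brauer traces $\Tr$ are alternating sums.
\item We fix a non-trivial character of $\mb F_p$, and $\LL(h)$ is the Artin--Schreier sheaf of a function $h$. We abbreviate ``universally locally acyclic'' to ULA.
\item For a chart $U\to\X$ of relative dimension $r$, the pullback of $\CC(\F)$ to $T^*\X\times_\X U\subset T^*U$ is by definition $(-1)^r\CC(\F|_U)$. This is consistent by \cite[Prop.\ 5.17]{S1}.
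\end{itemize}

\section{Preliminaries on nearby cycles}\label{s1}
From here to \ref{denom}, the field $k$ is algebraically closed.

\subsection{}
Let $X$ be a separated $k$-scheme of finite type. The letter $R$ denotes a valuation ring over $k$ with algebraically closed fraction field $L$, maximal ideal $\mathfrak m$ and residue field $\kappa$. We put $\Psi_R:=i^*\R j_*$, where $j\colon X_L\to X_R$ and $i\colon X_\kappa\to X_R$. For a valuation $v$ of a field, $\Psi_v$ means $\Psi_R$ for an extension of $v$ to an algebraic closure. We write $\Psi_s$ for an $s$-adic valuation. We use the following known results.
\begin{itemize}
\item[(N1)] For $\G\in D(X_L)$, the complex $\R j_*\G$ is the unique extension which is ULA over $R$ \cite[Thm.\ 1.7]{HS}. Hence $\Psi_R$ preserves constructibility and commutes with extensions of valuation rings, exterior products, smooth pullback and proper pushforward. Moreover $\Psi_R=\Psi_{R/\mathfrak p}\circ\Psi_{R_{\mathfrak p}}$ for every prime $\mathfrak p$.
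\item[(N2)] Being ULA over a base can be tested after base change to the rings $R$. If it holds over a local ring of the base, it holds over a neighborhood \cite[Thm.\ 1.6, Prop.\ 1.8]{HS}.
\item[(N3)] Let $S,S'$ be of finite type over $k$, and let a morphism $S'_R\to S$ and $\mc H\in D(S'_L)$ be given. Over an open set on which $\mc E\in D(X\times S)$ is ULA over $S$, we have $\Psi_R(\mc E\otimes\mc H)\cong\mc E\otimes\Psi_R(\mc H)$ ([SGA $4\frac12$, Th.\ finitude, App.\ 2.10] and a passage to the limit).
\item[(N4)] For $\mc E\in D(X\times S)$, there is a modification of $S$ over which the nearby cycles of $\mc E$ over a general base commute with every base change \cite[Thm.\ 2.1]{O}.
\item[(N5)] Assume that $\mc E$ is ULA over $S$ outside a closed set $Z$ quasi-finite over $S$. Then no modification is needed in (N4). For a geometric point $x$ of $X\times S$ and generizations $\tau\leftarrow\omega$ of its image in $S$, there is a distinguished triangle \cite[Prop.\ 2.8]{S1}
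\[
 \Psi(\mc E)_{x\leftarrow\tau}\to\Psi(\mc E)_{x\leftarrow\omega}\to\bigoplus_{z\in Z_{(x)}\times\tau}\Phi(\mc E)_{z\leftarrow\omega}\to .
\]
\item[(N6)] Let $X$ be smooth, $\F\in D(X)$, $h\in\Gamma(X,\mc O)\otimes R$, and $t\in L\setminus R$. If the differential of $h\bmod\mathfrak m$ at $x\in X(\kappa)$ is not in $\Ss(\F)$, then $\Psi_R(\F\otimes\LL(th))_x=0$. If $h$ is defined over $k$ and $x$ is isolated in $(dh)^{-1}\Ss(\F)$, this stalk has rank $(\CC(\F),dh)_x$. This is \cite[Prop.\ 6.5]{A}, which rests on \cite{Lau}, combined with Saito's Milnor formula.
\end{itemize}

\subsection{}\label{finite}
A generic phase concentrates the nearby cycles, for a simple reason.

\begin{lem}
Let $\kappa_0\supset k$ be a field, $\G\in D(X_{\kappa_0(s)})$, $g\in\Gamma(X,\mc O)$, and let $a>0$ be an integer. If $c$ is a new indeterminate, then $g$ takes finitely many values on the support of $\mc P:=\Psi_s(\G\otimes\LL(s^{-a}cg))$.
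\end{lem}
\begin{proof}
For $e\in k$, the automorphism $c\mapsto c+es^a$ of $\kappa_0(c,s)$ preserves the valuation and is trivial on the residue field. It extends to the algebraic closure with the same properties. Thus $\mc P\cong\mc P\otimes\LL(eg)$ for all $e\in k$.

If the claim failed, there would be a smooth connected curve in $X_\kappa$ on which $g$ is non-constant and some cohomology sheaf $\mc M$ of $\mc P$ is lisse and non-zero. The image of its fundamental group in $\pi_1(\mb A^1_\kappa)$ is open, so the $\LL(eg)$ give infinitely many characters. All of them factor through the finite monodromy group of $\mc M$, which is absurd.
\end{proof}

\subsection{}\label{twopar}
Let $\kappa\supset k$ be algebraically closed. For $\alpha=a/b\in[0,1]$ in lowest terms, let $v_\alpha$ be the valuation of $\kappa(t,u)$ induced by the $s$-adic valuation of $\kappa(\lambda,s)$ through $t=s^{-b}$, $u=\lambda s^{-a}$. Let $v_\alpha^+$ and $v_\alpha^-$ be its composites with the valuations at $\lambda=\infty$ and at $\lambda=0$.

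\begin{lem}
Let $\G\in D(X_{\kappa(t,u)})$. There are rational numbers $0=\alpha_0<\dots<\alpha_r=1$ and $\G_i\in D(X_\kappa)$ such that $\Psi_v(\G)$ is isomorphic to the pullback of $\G_i$ whenever $v$ is $v^+_{\alpha_i}$, $v^-_{\alpha_{i+1}}$, or $v_\beta$ with $\alpha_i<\beta<\alpha_{i+1}$.
\end{lem}
\begin{proof}
By (N4), there is a normal projective model $S$ of $\kappa(t,u)$ over which the nearby cycles of an extension of $\G$ commute with base change. Its strict localizations are irreducible, so $\Psi_v(\G)$ depends only on the center of $v$ on $S$. Embed $S$ in a projective space by polynomials $g_j(t,u)$. Take for the $\alpha_i$ the numbers $0$, $1$, and all $\alpha$ for which two distinct monomials occurring in the $g_j$ have the same $v_\alpha$-value. For fixed $i$, the valuations in the statement put these monomials in the same strict order. Their common center is the point whose $j$-th coordinate is the coefficient in $g_j$ of the dominant monomial.
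\end{proof}

\subsection{}\label{DL}
The next lemma is used only for Theorem B. It is a local form of the fixed point formula of Deligne and Lusztig \cite[Thm.\ 3.2]{DL}. We need a special case of a theorem of H.~Kato \cite[Thm.\ 1.3]{Ka}. If $\mc M$ is lisse on a normal subscheme of the generic fiber over a trait, then the ranks of the stalks of the nearby cycles of its extension by zero do not change when $\mc M$ is twisted by a character of order prime to $p$.

\begin{lem}
Let $\gamma$ be an automorphism of order prime to $p\ell$ of an affine $\kappa$-scheme $Z$ of finite type, and let $\G\in D(Z_{\kappa(s)})$ be equivariant. For $x\in Z^\gamma(\kappa)$, we have $\Tr(\gamma,\Psi_s(\G)_x)=\Tr(\gamma,\Psi_s(\G|_{Z^\gamma})_x)$.
\end{lem}
\begin{proof}
By additivity, it suffices to show that the left side vanishes when $\G$ is extended by zero from a lisse sheaf on a normal stratum with constant stabilizer $H\ne\langle\gamma\rangle$. Decompose the direct image of $\G$ on $Z/\gamma$ into isotypic parts $\G_\chi$. The left side is $\sum_\chi[\chi(\gamma)]\rk\Psi_s(\G_\chi)_x$. Let $\theta\ne1$ be a character of $\langle\gamma\rangle/H$. This group acts freely on the stratum, so $\G_{\chi\theta}$ is a twist of $\G_\chi$ by a character of order prime to $p$. By Kato's theorem the sum is unchanged on multiplication by $[\theta(\gamma)]\neq1$, so it is $0$.
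\end{proof}

\section{Weighted characteristic cycles}\label{s2}

\subsection{}\label{cut}
Let $f\colon X\to Y$ be a morphism of smooth schemes of finite type, of dimensions $n$ and $m$, and let $\F\in D(X)$. No properness is assumed. Put $E:=T^*X\oplus f^*T^*Y$, with points $(\xi,\eta)$ and projection $\pi\colon E\to T^*Y$. The group $\Gm$ acts by $\lambda(\xi,\eta)=(\lambda\xi,\eta)$. A pair $\sigma=(\phi,\psi)$ of functions on $X$ and $Y$ gives a section $d\sigma$ of $E$.

An irreducible space over $T^*Y$, or its generic point, is called \emph{visible} if the closure of its image has dimension $\ge m$. We write $z\equiv z'$ if $z-z'$ has no visible component.

We call $f$ \emph{small} if $X$ and $Y$ are affine with \'etale coordinates $x_i$ and $y_j$. In this case, let $V_X\subset\Gamma(X,\mc O)$ be a finite-dimensional subspace containing the polynomials of degree $\le3$ in a set of algebra generators which includes the $x_i$. Choose $V_Y$ likewise and put $V:=V_X\oplus V_Y$. Then $d\colon X\times V\to E$ is a surjection of vector bundles.

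\begin{lem}
Let $D\subset E$ be closed and irreducible. Then $d^{-1}(D)$ dominates $V$ if and only if $D$ is visible and $\dim D\ge n+m$.
\end{lem}
\begin{proof}
Necessity is a dimension count. For sufficiency, first let $Y$ be a point. We may assume $\dim D=n$. Fix $z\in D(k)$ over $x\in X$, and let $V_z$ consist of the $\phi$ with $d\phi(x)=z$. The differentials of a cubic polynomial at two distinct points can be prescribed. So the pairs $(x',\phi)\in d^{-1}(D)$ with $x'\ne x$ and $\phi\in V_z$ form a set of dimension $\le\dim V_z$. Hence $d^{-1}(D)\to V$ has a non-empty finite fiber. Both sides have the same dimension, so it is dominant.

In general, this case applied to $Y$ shows that $D\times_{T^*Y}(Y\times V_Y)$ dominates $V_Y$. Its geometric generic fiber is a subset of $T^*X$ of dimension $\dim D-m\ge n$, and we apply the first case again.
\end{proof}

If $\sigma$ is a geometric generic point of $V$, the map $d\sigma$ to $E$ is flat. We write $\sigma^*$ for the pullback of cycles. By the lemma, two $(n+m)$-cycles satisfy $z\equiv z'$ if and only if $\sigma^*z=\sigma^*z'$. We use $\psi^*$ and $\phi^*$ in the same way.

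\subsection{}\label{jet}
Fix $\alpha=a/b\in(0,1]$ in lowest terms, and put $t=s^{-b}$, $u=s^{-a}$.

\begin{dfn}
A \emph{test} consists of a small $X'\to Y'$ \'etale over $X\to Y$, a ring $R$, a non-zero $s\in\mathfrak m$, a pair $\sigma=(\phi,\psi)$ of functions on $X'$ and $Y'$ with coefficients in $R$, and a point $x\in X'(\kappa)$. Its \emph{value} is
\[
 \Psi_R\bigl(\F\otimes\LL(u\phi+t\,\psi\circ f)\bigr)_x,
\]
and its \emph{covector} is $d\sigma(x)\in E(\kappa)$. We let $C_\alpha\subset E$ be the closure of the set of covectors of tests with non-zero value.
\end{dfn}

The formation of $C_\alpha$ commutes with \'etale localization. For a family of pairs parametrized by $S$, let $\mc E_S$ be the extension by zero of $\F\otimes\LL(u\phi+t\,\psi\circ f)$ to $X\times S\times\mb A^1_s$. It is ULA over $S\times\mb A^1$ where $s\ne0$. By (N2), it is ULA along $\Omega\times\{0\}$, for $\Omega\subset X\times S$ open, if and only if all tests coming from $S(R)$ and centered in $\Omega$ have value $0$.

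The following lemma says that linear functions suffice to detect $C_\alpha$. The proof is the device of generating families.

\begin{lem}
Let $f$ be small, and let $A$ be the affine space of pairs $(\phi_0+\sum l_ix_i,\psi_0+\sum\mu_jy_j)$ for fixed $\phi_0,\psi_0$, so that $d\colon X\times A\cong E$. If $\mc E_A$ is ULA along $\Omega\times\{0\}$ for an open $\Omega\subset E$, then $\Omega\cap C_\alpha=\emptyset$.
\end{lem}
\begin{proof}
Take a test $(\phi,\psi,x_0)$ with covector $d(x_0,\sigma_0)\in\Omega$. We may assume $X'=X$ and $Y'=Y$. For $\sigma\in A$, put $(\phi',\psi'):=(\phi,\psi)-\sigma$. Denote points of $X\times A\times X\times Y$ by $(x,\sigma,x',y')$. The sheaf $\mc H:=\LL(u\phi'(x')+t\psi'(y'))$ does not involve $x$. By (N3), $\Psi_R(\mc E_A\otimes\mc H)$ vanishes at $o:=(x_0,\sigma_0,x_0,f(x_0))$.

Put $w_i:=x_i'-x_i$ and $v_j:=y'_j-y_j(f(x))$. Near $o$ we can write
\[
 \phi'(x')-\phi'(x)=\sum w_il'_i,\qquad\psi'(y')-\psi'(f(x))=\sum v_j\mu'_j,
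\]
where $l_i'+l_i$ and $\mu'_j+\mu_j$ do not depend on $\sigma$. Thus $(x,w,l',v,\mu')$ is an \'etale map to $X\times\mb A^{2n+2m}$ over $R$, and it sends $o$ to $(x_0,0)$. Moreover $\mc E_A\otimes\mc H$ is the pullback of
\[
 \bigl(\F\otimes\LL(u\phi+t\,\psi\circ f)\bigr)\boxtimes\LL\bigl(u\textstyle\sum w_il'_i\bigr)\boxtimes\LL\bigl(t\sum v_j\mu'_j\bigr).
\]
By (N6), the nearby cycles of the last two factors have rank $1$ at the origin. By (N1), the value of the test is $0$.
\end{proof}

\subsection{}\label{milnor}
\begin{prop}
There is a unique $\mb Z[1/p]$-linear combination $\CC_\alpha=\CC_\alpha(\F)$ of visible $(n+m)$-dimensional components of $C_\alpha$ with the following property. For every \'etale local pair $\sigma=(\phi,\psi)$ over $k$ and every isolated point $x$ of $(d\sigma)^{-1}(C_\alpha)$,
\begin{equation}\label{eqmil}
 \rk\Psi_s\bigl(\F\otimes\LL(u\phi+t\,\psi\circ f)\bigr)_x=(\CC_\alpha,d\sigma)_x .
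\end{equation}
If $f$ is small and $\sigma$ is generic in $V$, these nearby cycles have finite support, and the $0$-cycle of their ranks is $\sigma^*\CC_\alpha$.
\end{prop}
\begin{proof}
Let $f$ be small. For generic $\sigma$, the support is finite by Lemma \ref{finite} applied to a basis of $V_X$. Let $Z\subset X\times V$ be its closure; it is contained in $d^{-1}(C_\alpha)$. Outside $Z\times\{0\}$, the complex $\mc E_V$ is ULA over the local ring of $V\times\mb A^1$ at the generic point of $V\times\{0\}$, hence over a neighborhood by (N2). By Lemma \ref{jet}, $d^{-1}(C_\alpha)$ coincides with $Z$ over a dense open subset of $V$. By Lemma \ref{cut}, the components of $Z$ are therefore the $d^{-1}(D)$, for $D$ a visible $(n+m)$-dimensional component of $C_\alpha$.

Let $\rho_D$ be the rank of the nearby cycles at the generic point of $d^{-1}(D)$, and let $q_D$ be the inseparable degree of $d^{-1}(D)\to V$. Put $\CC_\alpha:=\sum(\rho_D/q_D)[D]$. This gives the last assertion.

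Now let $\sigma\in V(k)$ and let $x$ be isolated. Near $(x,\sigma,0)$ we can apply (N5) to $\mc E_V$ and the closed set $d^{-1}(C_\alpha)\times\{0\}$, with $\omega$ generic in $V\times\mb A^1$. For $\tau$ generic in $\{\sigma\}\times\mb A^1$, the third term of the triangle vanishes. For $\tau$ generic in $V\times\{0\}$, the first term vanishes. Hence the left side of \eqref{eqmil} is $\sum\rho_Dn_D$, where $n_D$ is the number of points of the geometric generic fiber of $d^{-1}(D)$ which specialize to $(x,\sigma)$. Since $(D,d\sigma)_x=n_Dq_D$, we get \eqref{eqmil} for the members of $V$.

A general member of $V$ meets each $D$ in isolated points lying on no other component. So \eqref{eqmil} for $V$ already determines the cycle, and this remains so after \'etale pullback. The cycle is thus unchanged when we localize and enlarge $V$, and the local constructions glue.
\end{proof}

By \'etale descent, $\CC_\alpha$ is also defined for algebraic spaces and Deligne--Mumford stacks. By Galois descent, it is defined over any perfect field.

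\subsection{}\label{props}
\begin{lem}
Define $\Sigma\colon E\to T^*X$ by $(\xi,\eta)\mapsto\xi+df(\eta)$.
\begin{enumerate}
\item We have $C_1\subset\Sigma^{-1}\Ss(\F)$ and $\CC_1=\Sigma^*\CC(\F)$.
\item For $\alpha<1$, we have $df(\eta)\in\Ss(\F)$ on $C_\alpha$. Moreover $\CC_\alpha$ is invariant under the translations $\xi\mapsto\xi+df(\theta)$ for $\theta\in f^*T^*Y$.
\item Let $\alpha<1$. Consider the pullback of $\F$ to $X\times\mb A^1_w$ and the morphism to $Y\times\mb A^1$ (resp.\ to $Y$). Its invariants satisfy $C'_\alpha\subset C_\alpha\times H$ and $\CC'_\alpha=-\CC_\alpha\times[H]$, where $H=\{(w,\xi_w,\eta_w)\mid\eta_w=0\}$ (resp.\ $H=\{(w,\xi_w)\mid\xi_w=0\}$).
\end{enumerate}
\end{lem}
\begin{proof}
The phase is $t\cdot(\psi\circ f+s^{b-a}\phi)$. So (N6) gives 1 and the first half of 2; note that all components of $\Sigma^{-1}\Ss(\F)$ are visible. Replacing $(\phi,\psi)$ by $(\phi+\psi'\circ f,\psi-s^{b-a}\psi')$ does not change the phase. Hence $C_\alpha$ is stable under the translations, and so is each of its components.

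For 3, we test with linear functions, by Lemma \ref{jet}. The sheaf is then an exterior product whose second factor is $\LL((t\mu+ul)w)$ (resp.\ $\LL(ulw)$). This factor has no nearby cycles if $\mu$ (resp.\ $l$) is a unit, which gives the inclusion. Now add $w^{p+1}$ to $\psi$ (resp.\ to $\phi$) in \eqref{eqmil}. By (N1) and (N6), the rank at $w=0$ is multiplied by $-p$. The intersection number with $\CC_\alpha\times[H]$ is $p$ times the old one. This determines $\CC'_\alpha$.
\end{proof}

\subsection{}\label{vary}
For a cycle $z$ on $E$, put $z^+:=\lim_{\lambda\to0}\lambda z$ and $z^-:=\lim_{\lambda\to\infty}\lambda z$, the limits being specializations of cycles. Thus $z^-$ is the specialization of $z$ to the normal cone of $\{\xi=0\}$.

\begin{prop}
There are rational numbers $0=\alpha_0<\dots<\alpha_r=1$ and $\Gm$-invariant cycles $z_i$ such that $\CC_\beta=z_i$ for $\alpha_i<\beta<\alpha_{i+1}$, and
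\[
 \CC_{\alpha_i}^+\equiv z_i\quad(0<i<r),\qquad\CC_{\alpha_{i+1}}^-\equiv z_i\quad(0\le i<r).
\]
Put $\CC_{0+}:=z_0$. The image in $T^*Y$ of each of its components has dimension $m$. If $Y$ is affine with coordinates and $\psi$ is generic in $V_Y$, then $\mc P:=\Psi_s(\F\otimes\LL(s^{-1}\psi\circ f))$ is supported on finitely many fibers of $f$, and
\begin{equation}\label{eqzero}
 \psi^*\CC_{0+}=\CC(\mc P).
\end{equation}
\end{prop}
\begin{proof}
We may assume $f$ small. Let $\sigma=(\phi,\psi)$ be generic in $V$. Apply Lemma \ref{twopar} to $\G=\F\otimes\LL(u\phi+t\,\psi\circ f)$, where $t$ and $u$ are now independent.

For $\alpha>0$, the pair $(\lambda\phi,\psi)$ is again generic. So $\Psi_{v_\alpha}(\G)$ has finite support and its $0$-cycle of ranks is $\sigma^*(\lambda^{-1}\CC_\alpha)$. On complexes with finite support, nearby cycles induce the specialization of $0$-cycles, and specialization commutes with flat pullback. By the transitivity in (N1), the $0$-cycle of $\Psi_{v_\alpha^\pm}(\G)$ is therefore $\sigma^*\CC^\pm_\alpha$. The first assertion follows from Lemmas \ref{twopar} and \ref{cut}.

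By transitivity again, $\Psi_{v_0^+}(\G)$ is the complex of nearby cycles of $\mc P\otimes\LL(\lambda\phi)$ at $\lambda=\infty$. Its $0$-cycle is $\phi^*\CC(\mc P)$, by Proposition \ref{milnor} and Lemma \ref{props} with a point as target. Hence $\phi^*\psi^*z_0=\phi^*\CC(\mc P)$, which gives \eqref{eqzero}. The claim on the support of $\mc P$ is Lemma \ref{finite} for a basis of $V_Y$. So for a component $D$ of $z_0$, the closure of $\pi(D)$ meets the graph of $d\psi$ in a finite set. Since $D$ is visible, this closure has dimension $m$ by Lemma \ref{cut}.
\end{proof}

\section{Denominators}\label{s3}

\subsection{}\label{transv}
\begin{lem}
Let $U$ be smooth of dimension $e$, and let $z$ be a smooth point of an $e$-dimensional subvariety $A\subset T^*U$. There is a local function whose differential meets $A$ transversally at $z$, possibly after replacing $(U,A,z)$ by $(U\times\mb A^1,A\times T^*_{\mb A^1}\mb A^1,(z,0))$ when $p=2$.
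\end{lem}
\begin{proof}
In coordinates, $T_zA$ is the image of a $2e\times e$ matrix with blocks $M$, $N$. A function with the given differential and with Hessian $S$ is transversal if $\det(N-SM)\neq0$. A half-dimensional subspace $T$ of a symplectic space has a Lagrangian complement: choose $v\notin T\cup T^\perp$ and use induction in $v^\perp/v$. Graphs are dense in the Lagrangian Grassmannian, so some symmetric $S$ satisfies the condition. For $p\ne2$ it is a Hessian.

For $p=2$, the Hessians are the alternating matrices. Write $S=H+v\,{}^{\mathrm t}v$ with $H$ alternating. Then
\[
 \det(N-SM)=\det(N-HM)+\det\begin{pmatrix}N-HM&-v\\-{}^{\mathrm t}vM&0\end{pmatrix}.
\]
If the first term is non-zero, we use $H$. Otherwise we use the Hessian $\left(\begin{smallmatrix}H&v\\{}^{\mathrm t}v&0\end{smallmatrix}\right)$ on $U\times\mb A^1$.
\end{proof}

\subsection{}\label{denom}
\begin{prop}
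Let $\alpha<1$, and let $D$ be a component of $\CC_\alpha$ with coefficient $c$. Let $h_1,\dots,h_m$ be rational functions on the closure of $\pi(D)$, and let $g_1,\dots,g_n\in k(D)$. Assume that $k(D)/k(h,g)$ is finite, of inseparable degree $q$. Then $cq\in\mb Z$.
\end{prop}
\begin{proof}
Shrink $D$ so that it is smooth and open in $C_\alpha$, the $h_j$ are regular along $\pi(D)$, and $(h,g)$ is a quasi-finite morphism of local degree $q$ everywhere. Let $A$ be a component of a fiber of $g$. Both $A$ and the closure $A'$ of $\pi(A)$ have dimension $m$. Take a general $z\in A$. Let $q_0$ be the multiplicity of $A$ in the fiber times the local degree of $A\to A'$ at $z$. Cut $D$ by $g=g(z)$ and by $m$ equations on $T^*Y$ having multiplicity $\mu$ on $A'$ at $\pi(z)$. By the projection formula, the result has multiplicity $q_0\mu$ at $z$. In particular $q_0$ divides $q$, and it suffices to show that $cq_0\in\mb Z$.

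By Lemma \ref{transv}, choose $\psi$ such that $d\psi$ is transversal to $A'$ at $\pi(z)$. If this requires passing to $Y\times\mb A^1$, we use Lemma \ref{props}.3 and add $\xi_w$ to the $g_i$; this changes the sign of $c$ and preserves $q_0$. The intersection of $D$ with $\{\eta=d\psi\}\cong T^*X$ is proper near $z$, because $n$ further equations cut it down to $z$. Write it as $\sum e_j[D_j]$ near $z$. Then $q_0=\sum e_j\,(D_j,\{g=g(z)\})_z$.

It remains to see that $ce_j\in\mb Z$. Choose $\phi$ such that $d\phi$ is transversal to $D_j$ at a general point, passing to $X\times\mb A^1$ by Lemma \ref{props}.3 if necessary. Then \eqref{eqmil} for $(\phi,\psi)$ shows that $\pm ce_j$ is a rank.
\end{proof}

\subsection{}\label{symb}
From now on, $k$ is any perfect field of characteristic $p$. For a field $F\supset k$, the Milnor $K$-groups $K_i(F)$ have no $p$-torsion \cite{Iz}, and $d\log\colon K_i(F)/p\to\Omega^i_F$ is injective \cite[Thm.\ 2.1]{BK}.

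\begin{lem}
Let $F/k$ be finitely generated of transcendence degree $r$.
\begin{enumerate}
\item Let $i\le r$ and $a\in K_i(F)[1/p]$. If $a\cdot K_{r-i}(F)\subset K_r(F)$, then $a\in K_i(F)$.
\item A symbol $\{x_1,\dots,x_r\}$ is divisible by the inseparable degree of $F/k(x)$ if this extension is finite, and by every power of $p$ otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
If 1 fails, write $a=a'/p^e$ with $e>0$ and $d\log a'\ne0$. The pairing $\Omega^i_F\times\Omega^{r-i}_F\to\Omega^r_F$ is perfect and logarithmic forms span. So $a'b$ is not divisible by $p$ for some $b\in K_{r-i}(F)$, a contradiction.

For 2, let $F''/F'$ be purely inseparable of degree $p$, with $F'$ finitely generated of transcendence degree $r$. The map $\Omega^r_{F'}\to\Omega^r_{F''}$ is zero, so $K_r(F')$ maps into $pK_r(F'')$. The first case follows by induction. In the second case $\Omega^r_{k(x)}=0$, so $K_r(k(x))$ is $p$-divisible.
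\end{proof}

Let $D$ and $c$ be as in \ref{denom}, and let $b\in T^*Y$ be the image of the generic point of $D$. Inseparable degrees are insensitive to \'etale localization and to passing to $\overline k$. By Proposition \ref{denom} and part 2, every $c\cdot\{h,g\}$ is integral. By part 1, we conclude that
\begin{equation}\label{eqint}
 c\cdot K_m(k(b))\subset K_m(k(D))\quad\text{inside }K_m(k(D))[1/p].
\end{equation}

\subsection{}\label{flat}
We use Rost's complexes $\Cx(T,d)$, recalled in \ref{rost}. Let $Y$ be a smooth algebraic space of dimension $m$, and let $T$ be an algebraic space of finite type over $T^*Y$.

\begin{dfn}
Let $w\in T$ have image $b\in T^*Y$. An element $a\in K_*(k(w))[1/p]$ is \emph{admissible} if $a\cdot K_m(k(b))\subset K_*(k(w))$, and if for every chart $U\to Y$ its pullback to $T\times_YU$ satisfies the same condition relative to $T^*U$ and $\dim U$. Let $\Cx^\flat(T,d)$ consist of the admissible elements in the quotient of $\Cx(T,d)[1/p]$ by the subcomplex supported at non-visible points.
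\end{dfn}

\begin{lem}
\begin{enumerate}
\item $\Cx^\flat(T,d)$ is a complex receiving a map from $\Cx(T,d)$. These complexes are preserved by smooth pullback, pushforward, multiplication by units and boundary maps, all taken over $T^*Y$, and by base change to charts of $Y$.
\item If $T'\to T$ is a torsor under a vector bundle of rank $e$, then $\Cx^\flat(T,d)\to\Cx^\flat(T',d+e)$ is a quasi-isomorphism.
\item For a closed $B\subset T^*Y$, we have $\Cx^\flat(B,m)=\Cx(B,m)$.
\end{enumerate}
\end{lem}
\begin{proof}
All the operations commute with base change to charts and preserve the non-visible part. Restrictions, norms and multiplication by units commute, up to sign, with multiplication by $K_m(k(b))$. Consider a residue $\partial$ from $w$ to $w'$, and units $\overline h_1,\dots,\overline h_m$ of the residue field of the image $b'$ of $w'$. After a Nisnevich localization, $Y$ is a scheme and they lift to units $h_j$ near $b'$. Then $\partial(a)\cdot\{\overline h\}=\pm\partial(a\cdot\{h\})$ is integral. This proves 1.

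For 2, the short exact sequences for closed subspaces and noetherian induction reduce us to $T'=T\times\mb A^1$ with $T$ an affine scheme. Here Rost \cite[(9.1)]{R} gives a retraction and a chain homotopy which are composites of the operations in 1. They therefore act on $\Cx^\flat$.

For 3, a point contributing in degree $i$ has dimension $m+i$. It is visible, and Lemma \ref{symb}.1 applies.
\end{proof}

\section{The pushforward formula}\label{s4}

\subsection{}\label{def}
We first recall the definition of $f_!$. Let $f$ and $\F$ be as in Theorem A. For a chart $U\to\Y$, we use the notation of \S\ref{s2} for $X_U:=\X\times_\Y U\to U$. We multiply all cycles by $(-1)^{\dim U-\dim\Y}$. Put
\[
 W_U:=(df)^{-1}\Ss(\F|_{X_U})\subset f^*T^*U,\qquad N_U:=\{(\xi,\eta)\in E\mid\eta\in W_U\},
\]
and let $B_U\subset T^*U$ be the image of $W_U$. Let $\mc N_U$ be the quotient stack of $N_U$ by the translation action of $f^*T^*U$ on $\xi$. It is the vector bundle stack given by the cotangent complex of $f$. The objects $\mc N_U$, $W_U$, $B_U$ commute with smooth base change in $U$, so they descend to
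\[
 \mc N\to\mc W\to\mc B=f_\circ\Ss(\F),
\]
and the second morphism is proper. A smooth morphism is locally \'etale over an affine space. So a cycle on $\mc N$ is a family of translation invariant cycles on the $N_U$ compatible with \'etale maps and with $U\times\mb A^1\to U$. By Lemma \ref{props}, each $\CC_\alpha$ with $\alpha<1$ is a cycle on $\mc N$.

The cone $\mathfrak c:=(\Sigma^*\CC(\F))^-=\CC_1^-$ is also a cycle on $\mc N$ (cf.\ \cite{BF}). Indeed, $\lambda\CC_1$ is invariant under $(\xi,\eta)\mapsto(\xi+df(\theta),\eta-\theta/\lambda)$. On $U\times\mb A^1$ it acquires the factor $\{\xi_w/\lambda+\eta_w=0\}$. Now let $\lambda\to\infty$.

Take a full atlas $Y_0\to\Y$ (see \ref{rost}), with \v Cech nerve $Y_\bullet$. Let $T_\bullet$ be the \v Cech nerve of $N_{Y_0}\to\mc N$. Each $T_j\to W_{Y_j}$ is a tower of torsors under vector bundles, and the faces induce smooth maps $T_j\to T_{j-1}\times_{Y_{j-1}}Y_j$. Omitting the dimension indices, we get maps of total complexes
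\begin{equation}\label{zig}
 \Cx(T_\bullet)\xleftarrow{\ \sim\ }\Cx(W_{Y_\bullet})\longrightarrow\Cx(B_{Y_\bullet}).
\end{equation}
A cycle $z$ on $\mc N$ of the dimension of $\mathfrak c$ defines a class in $H_0\Cx(T_\bullet)$. We denote its image in $\CH_{\dim\Y}(\mc B)$ by $\int z$, and put $f_!\CC(\F):=\int\mathfrak c$. For schemes, this is the refined Gysin pullback by $df$ followed by the pushforward, because $df$ is the composite of the inclusion of $\{\xi=0\}$ and the smooth map $\Sigma$.

The same definition applies, with rational coefficients, to a morphism of Deligne--Mumford type and to any cycle carried by a closed conical subset whose base is proper over $\Y$.

\subsection{}\label{redA}
We reduce both theorems to the following index formula, which is proved in \ref{index}.
\begin{itemize}
\item[(I)] Let $X$ be a smooth Deligne--Mumford stack of finite type over an algebraically closed field, with finite inertia of order prime to $p\ell$. If $\mc P\in D(X)$ has proper support, then $\chi(X,\mc P)=\deg0^!\CCt(\mc P)$, where $0$ is the zero section.
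\end{itemize}
For an algebraic space, $\CCt$ is just $\CC$.

\begin{prop}
Theorem A holds for $(f,\F)$, provided that {\rm(I)} holds for the complexes supported on a geometric fiber of $\mathrm{Supp}(\F|_{X_U})\to U$, for all affine charts $U$.
\end{prop}
\begin{proof}
By Lemma \ref{flat}, the diagram \eqref{zig} maps to the analogous diagram for $\Cx^\flat$. There the left arrow is still a quasi-isomorphism and the right term is unchanged. Thus $\int$ extends to admissible cycles on $\mc N$ modulo $\equiv$, with values in the integral Chow group.

For $\alpha<1$, the cycle $\CC_\alpha$ is admissible on $T_0$. Indeed, \eqref{eqint} holds on $N_U$ for every chart $U\to Y_0$. The fiber product of $N_U$ and $T_0\times_{Y_0}U$ over $\mc N_U$ is a torsor under a vector bundle over each of them. The condition is insensitive to purely transcendental extensions of $k(D)$, since these are split injective on Milnor $K$-theory.

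\emph{Step 1: the rational equivalence.} Take the cycle on $\mc N\times\mb P^1$ swept out by the $\lambda\CC_\alpha$, multiply it by the symbol $\{\lambda\}$, and push it forward to $\mc N$. This gives an element $\Gamma_\alpha\in\Cx^\flat_1(T_0)$ whose two pullbacks to $T_1$ agree, and
\[
 \partial\Gamma_\alpha=\CC^+_\alpha-\CC^-_\alpha .
\]
It vanishes when $\CC_\alpha$ is $\Gm$-invariant. By Proposition \ref{vary}, the sum $\sum_{0<\alpha<1}\Gamma_\alpha$ is finite on each chart, and its boundary telescopes to $\mathfrak c-\CC_{0+}$ in $\Cx^\flat(T_\bullet)$. Therefore
\[
 f_!\CC(\F)=\int\CC_{0+}.
\]

\emph{Step 2: the end point.} By Proposition \ref{vary}, $\CC_{0+}$ lies over a closed substack $\mc B'\subset\mc B$ of dimension $\le\dim\Y$. We enlarge $\mc B'$ so as to contain $\Ss(\R f_*\F)$. The latter lies in $\mc B$ because proper pushforward preserves local acyclicity (cf.\ \cite[Lemma 2.2]{B}). Then $\int\CC_{0+}$ is defined in $\CH_{\dim\Y}(\mc B')$. The complexes for $\mc B'$ are concentrated in degree $0$, so this is a group of cycles.

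It remains to prove an equality of cycles. We may do so on an affine chart $U$ with coordinates, over $\overline k$, with rational coefficients, and after applying $\psi^*$ for a generic $\psi$. Flat pullback commutes with $\int$. Dropping the common sign, we obtain
\[
 \psi^*\!\int\CC_{0+}=f_*0^!\CC(\mc P)=\sum_y\chi\bigl(f^{-1}(y),\mc P\bigr)[y]
\]
from \eqref{eqzero} and (I). By proper base change, the right side is the $0$-cycle of ranks of $\Psi_s(\R f_*\F\otimes\LL(s^{-1}\psi))$. This is $\psi^*\CC(\R f_*\F)$ by Proposition \ref{milnor} and Lemma \ref{props}.1.
\end{proof}

\subsection{}\label{redB}
\begin{prop}
Theorem B holds for $(f,\F)$, provided that {\rm(I)} holds for the complexes as in {\rm\ref{redA}} whose support has stabilizers of order prime to $p$.
\end{prop}
\begin{proof}
Fix a chart $U\to\Y$ and work over $\overline k$. A point $(x,\gamma)$ of $\mc I_U$ has an \'etale neighborhood $Z^\gamma$, where $Z$ is an affine scheme \'etale over $X_U$, on which $\gamma$ acts over $U$ and $\F$ is equivariant. By averaging, every function $\phi$ on $Z^\gamma$ extends to an invariant function on $Z$.

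Put $\CCt_\alpha:=\sum[\zeta]\CC_\alpha(\F_\zeta)$, formed for $\mc I_U\to U$. Let $D$ be a component with non-zero coefficient. For a generic pair $(\phi,\psi)$ on $Z^\gamma$ and a point $x$ at which it meets $D$, the trace of $\gamma$ on the value of the test is non-zero by Proposition \ref{milnor}. Extend $\phi$ invariantly. By Lemma \ref{DL}, the resulting test on $Z$ has non-zero value. Hence $D\subset C_\alpha(\F)$. For $\alpha=1$, Lemma \ref{props} now gives the first assertion of Theorem B. For $\alpha<1$, it shows that $\CCt_\alpha$ lies over $f_\circ\Ss(\F)$. So Step 1 above applies to $f\iota$, with no integrality to check, and gives $(f\iota)_!\CCt(\F)=\int\CCt_{0+}$.

We claim that $\psi^*\CCt_{0+}=\CCt(\mc P)$, with $\mc P$ as in \ref{vary}. Keep the generic pair and the invariant extension, and let $\G=\F\otimes\LL(u\phi+t\,\psi\circ f)$ on $Z$. For small $\beta>0$ and $x\in Z^\gamma$, the following have the same trace:
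\[
 \Psi_{v_\beta}(\G|_{Z^\gamma})_x,\qquad\Psi_{v_\beta}(\G)_x,\qquad\Psi_{v_0^+}(\G)_x,\qquad\Psi_{1/\lambda}\bigl(\mc P|_{Z^\gamma}\otimes\LL(\lambda\phi)\bigr)_x .
\]
The outer comparisons are Lemma \ref{DL}. The middle one is Lemma \ref{twopar}, applied to the isotypic parts of the direct image on $Z/\gamma$. By Proposition \ref{milnor}, the two sides of the claim agree after $\phi^*$, hence they agree.

Finally, suppose $d\psi(y)\notin f_\circ\Ss^{\mathrm w}(\F)$. By (N6), the support of $\mc P$ over $y$ has stabilizers of order prime to $p$, so (I) applies there. Proper base change holds for Deligne--Mumford stacks \cite{Z}. Step 2 above therefore shows that $\int\CCt_{0+}$ and $\CC(\R f_*\F)$ agree outside $f_\circ\Ss^{\mathrm w}(\F)$.
\end{proof}

\subsection{Proof of (I).}\label{index}
We use that $f_!$ preserves $\deg0^!$, by the functoriality of Gysin maps \cite{V}.

First let $\mc P$ be supported at a point $x$ with stabilizer $H$. The right side of (I) is the sum of $\Tr(\gamma,\mc P_x)/|Z_H(\gamma)|$ over the conjugacy classes of $H$. This equals $\rk\mc P_x^H=\chi(X,\mc P)$. By \ref{redA} and \ref{redB}, both theorems hold when $f$ is quasi-finite on the support.

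Next suppose that some morphism $X\to\mb P^r$ is quasi-finite on the support of $\mc P$. Pushing forward, we reduce (I) to Saito's index formula on $\mb P^r$ \cite[Thm.\ 7.13]{S1}. By \ref{redA}, Theorem A now holds for every projection $\Y\times\mb P^r\to\Y$.

In general, we use induction on the dimension of the support $Z$ of $\mc P$. Let $M$ be its coarse space. By Chow's lemma, there is a closed subscheme $M'\subset\mb P^r$ with a morphism $M'\to M$ which is an isomorphism over a dense open subspace. Let $\mc P'$ be the pullback of $\mc P$ to the closed substack $Z\times_MM'$ of $X\times\mb P^r$. By the previous case, (I) holds for $\mc P'$. Let $\mathrm{pr}$ be the projection to $X$. Theorem A for $\mc I\times\mb P^r\to\mc I$ and the $\mc P'_\zeta$ shows that (I) holds for $\R\mathrm{pr}_*\mc P'$. The cone of $\mc P\to\R\mathrm{pr}_*\mc P'$ has support of smaller dimension, and both sides of (I) are additive. This proves (I), and with it Theorems A and B.\qed

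\subsection{}\label{wild}
\begin{ex}
Let $\mb F_p$ act on $\mb P^1$ by translations, and let $\X=[\mb P^1/\mb F_p]$ map to a point. Let $j\colon\mb A^1=\mb A^1/\mb F_p\to\X$ be the open immersion, and let $x$ be the Artin--Schreier coordinate on the quotient. The sheaves $j_!\overline{\mb F}_\ell$ and $j_!\LL(x)$ become isomorphic on $\mb P^1$, so they have the same characteristic cycle. Both vanish on all non-identity components of the inertia stack. Their Euler characteristics, however, are $1$ and $0$. The right side of the formula in Theorem B would be $1/p$ for both.
\end{ex}

\appendix
\section{Chow groups of stacks}

\subsection{}\label{rost}
For an algebraic space $T$ of finite type, Rost's complex \cite{R} is
\[
 \Cx_i(T,d):=\bigoplus_{w\in T,\ \dim w=d+i}K_i(k(w)),\qquad H_0\Cx(T,d)=\CH_d(T).
\]
Rost works with schemes. His basic maps and their relations carry over to algebraic spaces, whose points have Nisnevich neighborhoods that are schemes (cf.\ \cite[\S6.1]{EG}). For a disjoint union we take the product of the complexes. With rational coefficients the complexes satisfy \'etale descent, and so extend to Deligne--Mumford stacks and all their proper morphisms \cite{G,V}.

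For an atlas $Z_0\to\mc Z$ with \v Cech nerve $Z_\bullet$, let $\Cx(Z_\bullet,d)$ be the product total complex of $j\mapsto\Cx(Z_j,d+\dim Z_j/\mc Z)$. We call the atlas \emph{full} if every field-valued point of $\mc Z$ lifts to it. Full atlases exist by \cite[Thm.\ 6.3]{LMB}. For such an atlas we put $\CH_d(\mc Z):=H_0\Cx(Z_\bullet,d)$, and similarly with other coefficients. This is the lisse extension of \cite{KR}, applied to Rost's complexes. We include the following lemma for the reader's convenience.

\begin{lem}
The homology of $\Cx(Z_\bullet,d)$ does not depend on the full atlas. If $\mc Z$ is of finite type with affine stabilizers, then $\CH_d(\mc Z)$ is Kresch's group $A_d(\mc Z)$.
\end{lem}
\begin{proof}
Comparing two atlases through their product, we reduce the first claim to showing that $\Cx(Z)\to\Cx(Z_\bullet)$ is a quasi-isomorphism for an algebraic space $Z$. By noetherian induction we may shrink $Z_{\mathrm{red}}$. So assume that there are an affine $U$ \'etale over $Z_0$ and a section $Z\to U$ cut out by relative coordinates. Pull back from $Z_{j+1}$ to $U\times_ZZ_j$ and specialize successively along these coordinates \cite[\S11]{R}. This contracts the augmented \v Cech complex.

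By pulling back full atlases, the groups $H_i(\mc Z)$ acquire projective pushforward, homotopy invariance and long localization sequences. A class in $A_d(\mc Z)$ is represented by a cycle on a vector bundle over a stack projective over $\mc Z$, and Kresch's relations follow from these functorialities. We thus get a map $A_d(\mc Z)\to\CH_d(\mc Z)$.

A quotient stack carries a vector bundle $E$ which is an algebraic space outside a closed set of arbitrarily large codimension. Points of dimension $<d$ do not occur in $\Cx(-,d)$. So the map is bijective in this case, and every class in $H_1$ is represented by rational functions on substacks of $E$.

In general, $\mc Z_{\mathrm{red}}$ has a non-empty open quotient substack $\mc U$ \cite[Prop.\ 3.5.9]{Kr}, with complement $\mc Z'$. Compare the exact sequence $A_d(\mc Z')\to A_d(\mc Z)\to A_d(\mc U)\to0$ of \cite[Thm.\ 2.1.12]{Kr} with our localization sequence. By induction, it suffices to show that the boundary of a class in $H_1(\mc U)$ comes from an element of $A_d(\mc Z')$ which vanishes in $A_d(\mc Z)$. Extend $E$ from $\mc U$ to a projective modification of $\mc Z$ \cite[\S2.3]{Kr}. The divisor of the representing functions is such an element.
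\end{proof}

\end{document}
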